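\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\Av}{\mathsf P}
\newcommand{\lev}{\mathsf n}

\title{The Landau Equation for Coulomb Particles with Vanishing Noise via a Many-Body Kato Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the spatially homogeneous Landau equation from $N$ point charges on the three-dimensional torus. The velocities change only through the exact repulsive Coulomb force, with a coupling $\alpha$ such that $N\alpha\to0$, arbitrarily slowly. The positions are perturbed by a scale-invariant noise of relative size $\kappa$, which is sent to zero after $N\to\infty$. On the time scale
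\[
\big(2\pi N\alpha^2\log(1/\alpha)\big)^{-1}
\]
predicted by Landau, the empirical velocity distribution converges to the solution of his equation, for large data and on arbitrary kinetic time intervals. The force is not truncated, and the Coulomb logarithm comes from the dynamics. The proof combines a Feynman--Kac estimate, a many-body Kato inequality, a pair corrector, and a logarithmic cutoff that removes close encounters of any number of particles.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

\subsection{Motivation}

Mean-field limit theorems describe a large particle system on time intervals of fixed length, where fluctuations are a small error. Over much longer times these fluctuations accumulate and change the dynamics. In a spatially homogeneous plasma they are the only effect present, since the mean force vanishes. Their description by Landau \cite{Landau} is the basis of collisional plasma theory, and its derivation from particles is a long-standing problem \cite{Spohn}.

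We start from the classical system. Let $\T^3=\R^3/\mathbb Z^3$, and let
\[
W(x)=\sum_{k\in2\pi\mathbb Z^3\setminus\{0\}}\frac{4\pi}{|k|^2}\,e^{ik\cdot x}
\]
be the periodic Coulomb potential, which equals $|x|^{-1}$ plus a smooth function near the origin. Newton's equations with coupling $\alpha>0$ are
\begin{equation}\label{eq:newton}
\dot X^i=V^i,\qquad \dot V^i=F_i:=-\alpha\sum_{j\ne i}\nabla W(X^i-X^j),\qquad i=1,\dots,N .
\end{equation}
The mean-field scaling is $\alpha\sim1/N$. Landau predicted that the velocity distribution evolves at the rate
\begin{equation}\label{eq:nu}
\nu:=2\pi N\alpha^2\Lambda,\qquad \Lambda:=\log(1/\alpha),
\end{equation}
and that in the time variable $\tau=\nu t$ it solves
\begin{equation}\label{eq:landau}
\partial_\tau f=\nabla\cdot\int_{\R^3}\mathfrak a_0(v-v_*)\big(f_*\nabla f-f\nabla f_*\big)\ud v_*,
\qquad
\mathfrak a_0(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
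\end{equation}
Here $f_*=f(v_*)$. The Coulomb logarithm $\Lambda$ appears because all length scales between the size of the box and the distance of closest approach $\alpha$ contribute equally.

We prove this prediction for a small random perturbation of \eqref{eq:newton}. Let $C^1,\dots,C^N$ be independent isotropic Cauchy processes in $\R^3$, so that $\E e^{ik\cdot C^i_t}=e^{-t|k|}$. Write $\langle v\rangle=(1+|v|^2)^{1/2}$. For $\kappa\in(0,1]$, consider
\begin{equation}\label{eq:system}
\mathrm dX^i_t=V^i_t\ud t+\kappa\langle V^i_t\rangle\ud C^i_t,\qquad
\mathrm dV^i_t=F_i\ud t,\qquad
\mu^N_t:=\frac1N\sum_{i=1}^N\delta_{V^i_t}.
\end{equation}

\medskip
\noindent\textbf{The role of the noise.}
The noise does not act on the velocities, so it contains no collision mechanism. Its role is to decorrelate the positions. A Cauchy process scales like free flight: over a time $t$, the random displacement is of order $\kappa\langle v\rangle t$, however small $t$ is. The perturbation is therefore equally weak on all the scales that make up $\Lambda$, and large-angle collisions still occur. A Brownian perturbation would instead dominate the free motion below some length, and would itself cut off the logarithm.

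\medskip
\noindent\textbf{Relation to prior work and contribution.}
Our starting point is the work of Wang and Zhao \cite{WZ}, which obtains sharp mean-field estimates for sequential diffusions with bounded kernels by comparing each particle with an independent one. Coulomb interactions and estimates beyond a fixed time interval are left there as directions for further study. We address both for the classical all-to-all system. We also compare one particle at a time with an independent one, but through a Dirichlet form instead of an entropy.

For the Coulomb force in three dimensions, even fixed time intervals are difficult. Feng and Wang \cite{FW3} derive the Vlasov--Poisson--Fokker--Planck equation for short times. Nam and Nguyen \cite{NN} treat sub-Coulomb forces with vanishing noise, and record the derivation of the Vlasov--Poisson system as open.

For the collisional dynamics with smooth potentials, there are consistency results \cite{BPS,DSR} and derivations from truncated hierarchies \cite{Winter,DLB}. Bodineau and Le Bris \cite{BLB} reach the kinetic time scale for a tagged particle in a gas whose particles do not interact with each other, and obtain a linear equation. The nonlinear equation \eqref{eq:landau} has been derived from Kac's stochastic system by Feng and Wang \cite{FW1,FW2} and by Tabary \cite{Tabary}. In that system the kernel $\mathfrak a_0$ is built into the microscopic dynamics. The regime considered here, a plasma below its Debye length, is studied formally in \cite{FB}. The use of a noise that disappears from the limit equation goes back to Olla, Varadhan and Yau \cite{OVY}.

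We know of no earlier derivation of the nonlinear equation \eqref{eq:landau} from the Coulomb force. This paper proves two results.
\begin{enumerate}
\item \emph{Landau's equation with its Coulomb logarithm.} As $N\to\infty$ and then $\kappa\to0$, the system \eqref{eq:system} converges to \eqref{eq:landau} on the time scale \eqref{eq:nu}. There is no restriction on the size of the data or on the length of the kinetic time interval.
\item \emph{The kinetic limit at fixed noise.} For every $\kappa>0$ the limit exists and solves an explicit regularization of \eqref{eq:landau}.
\end{enumerate}

\subsection{Main results}

Throughout, $T>0$ is fixed and the coupling $\alpha=\alpha_N$ satisfies
\begin{equation}\label{eq:regime}
\lambda:=N\alpha\longrightarrow0,\qquad \alpha\ge e^{-N}.
\end{equation}
The initial pairs $(X^i_0,V^i_0)$ are i.i.d.\ with law $\mathrm dx\otimes f_0(v)\ud v$, and are independent of the noise. We write $\mathcal W_1$ for the Wasserstein distance and $\mathcal S$ for the Schwartz space.

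\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}. Let $f\in C([0,T];\mathcal S(\R^3))$ be a nonnegative solution of \eqref{eq:landau} whose initial datum $f_0$ is a probability density. There exist $C,\kappa_0>0$, depending only on $T$ and $f$, such that for every $\kappa\in(0,\kappa_0]$,
\[
\lim_{N\to\infty}\Prob\Big(\sup_{0\le\tau\le T}\mathcal W_1\big(\mu^N_{\tau/\nu},f_\tau\big)>C\kappa\Big)=0 .
\]
\end{theorem}

\begin{corollary}\label{cor:chaos}
Under the same assumptions there is a sequence $\kappa_N\to0$ for which
$\sup_{\tau\le T}\mathcal W_1(\mu^N_{\tau/\nu},f_\tau)\to0$ in probability. Along this sequence, the law of $(V^1_{\tau/\nu},\dots,V^m_{\tau/\nu})$ converges weakly to $f_\tau^{\otimes m}$ for every $m\ge1$ and $\tau\le T$.
\end{corollary}

\begin{remark}[Admissible data]
Guillen and Silvestre \cite[Theorem 1.2]{GS} show that if $0\le f_0\le Ce^{-c|v|^2}$, then \eqref{eq:landau} has a unique global classical solution, which belongs to $\mathcal S$ at positive times. If also $f_0\in\mathcal S$, standard local theory gives continuity in $\mathcal S$ up to $\tau=0$. For all such data, Theorem~\ref{thm:main} holds for every $T$.
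\end{remark}

\begin{remark}[The scaling]
The Debye length is of order $\lambda^{-1/2}$, so $\lambda\to0$ says that the box is smaller than this length. No rate is required. For example, $\alpha=(N\log\log N)^{-1}$ is allowed, and then $\Lambda\sim\log N$. The constant $2\pi$ in \eqref{eq:nu} is Landau's.
\end{remark}

\begin{remark}[Scope]
The theorem does not cover the deterministic system \eqref{eq:newton}. The sequence $\kappa_N$ comes from a diagonal argument and may tend to zero very slowly.
\end{remark}

To describe the limit at fixed noise, set
\begin{equation}\label{eq:akappa}
\mathfrak a(z,\beta):=\frac1{\pi^2}\int_{S^2}\frac{\beta\;e\otimes e}{\beta^2+(e\cdot z)^2}\ud e,
\qquad
\mathfrak a_\kappa(v,v_*):=\mathfrak a\big(v-v_*,\kappa\langle v\rangle+\kappa\langle v_*\rangle\big).
\end{equation}
The kernel $\mathfrak a_\kappa$ is symmetric, nonnegative and bounded with all its derivatives. Replacing $\mathfrak a_0$ by $\mathfrak a_\kappa$ in \eqref{eq:landau} gives an operator $Q_\kappa$, with weak form
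\[
\langle Q_\kappa(\mu),\phi\rangle=\iint\nabla_v\cdot\Big(\mathfrak a_\kappa(v,v_*)\big(\nabla\phi(v)-\nabla\phi(v_*)\big)\Big)\,\mu(\mathrm dv)\,\mu(\mathrm dv_*).
\]

\begin{theorem}\label{thm:fixed}
Assume \eqref{eq:regime} and fix $\kappa\in(0,1]$. Let $f_0\in L^2(\R^3)$ be a probability density with finite second moment. The equation $\partial_\tau f^\kappa=Q_\kappa(f^\kappa)$ has a unique weak solution in $C([0,T];\mathcal P(\R^3))$ starting from $f_0$, and
\[
\sup_{0\le\tau\le T}\mathcal W_1\big(\mu^N_{\tau/\nu},f^\kappa_\tau\big)\longrightarrow0\qquad\text{in probability}.
\]
\end{theorem}

\paragraph{Proof strategy.}
The dynamics preserves Lebesgue measure. By a Feynman--Kac argument, an observable that is small compared with the Dirichlet form of the noise is negligible over the whole kinetic time. We add a pair corrector to $\sum_i\phi(V^i)$, as in the perturbed test function method \cite{PSV}. This produces the collision operator and three-body error terms. A Kato inequality, with a constant independent of the number and positions of the charges, shows that these terms are small wherever the electrostatic potential felt by a particle is small.

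Large-angle collisions and dense clusters are not small in this sense. We remove them with a cutoff in the logarithm of the potential. A particle entering a close encounter must cross many levels of the potential, and the Kato inequality bounds all these crossings together. The cutoff therefore costs little, and the motion inside an encounter never has to be resolved.

\paragraph{Organization of the article.}
Section~\ref{sec:prelim} contains the notation and two general estimates. Section~\ref{sec:collision} shows that the empirical measure approximately solves the kinetic equation. Section~\ref{sec:convergence} proves the two theorems.

\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Notation and conventions.}
Until Subsection~\ref{subsec:kappa}, $\kappa$ is fixed. Constants $C,c>0$ may depend on $\kappa$, $T$, $f_0$ and a test function $\phi$. They do not depend on $N$ or on the parameters $M\ge2$ and $\delta$ introduced below, unless a subscript says so. All statements are for $N$ large, depending on $M$ and $\delta$, and $o(1)$ refers to $N\to\infty$.

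We write $x_{ij}=x_i-x_j$ and $s_i=\langle v_i\rangle$. Let $D=(-\Delta)^{1/2}$, and let $D_i$ be this operator in the variable $x_i$. The generator of \eqref{eq:system} is
\[
\mathcal L=\sum_i\big(v_i\cdot\nabla_{x_i}+F_i\cdot\nabla_{v_i}\big)-\kappa\DD,\qquad \DD:=\sum_is_iD_i .
\]
The L\'evy measure of $-D$ is $\lev(\mathrm dy)=\pi^{-2}|y|^{-4}\ud y$. When particle $j$ jumps by $y$, we denote the new value of a function $g$ by $g^+$, and set
\[
[g]=g^+-g,\qquad \Gamma_j(g)=\int[g]^2\,\lev(\mathrm dy).
\]
The average over $x_i\in\T^3$ is denoted by $\Av_i$. On $\T^3$ we write $\|g\|_{\dot H^{1/2}}^2=\langle g,Dg\rangle$.

Near the origin $DW-\frac2\pi|x|^{-2}$ is smooth, so $DW\ge c|x|^{-2}-C$. Choose $C_0$ such that $W+C_0\ge1$. Let $\varrho$ be a smooth radial probability density supported in the unit ball, and let $\varrho_\alpha=\alpha^{-3}\varrho(\cdot/\alpha)$. As a tool in the proof we use the softened potential and distance
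\[
\omega:=W*\varrho_\alpha+C_0,\qquad d(x):=|x|+\alpha,\qquad d_{ij}:=d(x_{ij}).
\]
They satisfy
\begin{equation}\label{eq:omega}
\frac cd\le\omega\le\frac Cd,\qquad |\nabla\omega|\le\frac C{d^2},\qquad \frac c{d^2}-C\le D\omega\le\frac C{d^2},\qquad DW\ge D\omega-\frac{C\alpha^2}{d^4}.
\end{equation}
The last bound follows from Taylor's formula for $|x|\ge2\alpha$, and from $DW\ge-C$ otherwise. By the mean value property, $\nabla\omega=\nabla W$ for $|x|\ge\alpha$.

The energy and its drift are
\begin{equation}\label{eq:energy}
\mathcal E=\frac12\sum_i|v_i|^2+\frac\alpha2\sum_{i\ne j}\big(W(x_{ij})+C_0\big),
\qquad
\mathcal L\mathcal E=-\kappa\alpha\sum_{i\ne j}s_i\,DW(x_{ij}).
\end{equation}
While $\mathcal E$ is bounded the particles stay apart, so the coefficients of \eqref{eq:system} are smooth. Up to the exit time from a sublevel set of $\mathcal E$, Dynkin's formula gives an upper bound on $\E\mathcal E$: truncate $W$ from above and use monotone convergence. Since $\mathcal L\mathcal E\le C_N\mathcal E$, the system has a unique global solution. Define
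\[
t_M:=\inf\{t:\mathcal E_t>MN\}\wedge\frac T\nu,\qquad
\mathcal V_M:=\Big\{v\in\R^{3N}:\sum_i|v_i|^2\le2MN\Big\}.
\]
On $\mathcal V_M$ we have $\sum_is_i\le CN\sqrt M$.

We write $b\preceq b'$ for an inequality between quadratic forms on $L^2(\T^{3N})$ that holds for each fixed $v\in\mathcal V_M$. Functions act by multiplication. All error terms will be compared with
\[
\HH:=\DD+N\nu .
\]
By \eqref{eq:nu} and \eqref{eq:regime},
\begin{equation}\label{eq:negligible}
N^2\alpha^2+\lambda\DD\preceq o(1)\,\HH .
\end{equation}

The first lemma is a form of the Feynman--Kac estimate used for hydrodynamic limits \cite[Appendix~1, Section~7]{KL}.

\begin{lemma}\label{lem:FK}
Let $\varepsilon>0$ be independent of $N$. Let $b$ be a Borel function on $\T^{3N}\times\mathcal V_M$ with $|b|\le(N/\alpha)^3$ and $b\preceq\varepsilon\HH$. Then
\[
\E\sup_{t\le t_M}\int_0^tb(X_r,V_r)\ud r\le C\varepsilon N\log M .
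\]
\end{lemma}

\begin{proof}
Smooth the force at distances that cannot occur before $t_M$. Set $\tilde b=\kappa\varepsilon^{-1}b$ for $v\in\mathcal V_M$, and $\tilde b=0$ otherwise. The first-order part of the modified generator is skew-symmetric in $L^2(\mathrm dx\ud v)$, and $\tilde b-\kappa\DD\le\kappa N\nu$ as forms. The Feynman--Kac semigroup with potential $\tilde b$ therefore has norm at most $e^{\kappa N\nu t}$ on $L^2$. Pair it with the initial density and with $\one_{\mathcal V_M}$. Since $|\mathcal V_M|\le(CM)^{3N/2}$, we obtain for $t\le T/\nu$
\[
\E\Big(e^{\int_0^t\tilde b}\,\one_{\{t<t_M\}}\Big)\le\|f_0\|_{L^2}^N\,|\mathcal V_M|^{1/2}e^{\kappa NT}\le e^{CN\log M}.
\]
A grid in $[0,T/\nu]$ with mesh $1/\|\tilde b\|_\infty$ has at most $e^{CN}$ points, by \eqref{eq:regime}. Replacing $t$ by the preceding grid point changes $\int_0^t\tilde b$ by at most one. Hence $\E\exp(\sup_{t\le t_M}\int_0^t\tilde b)\le e^{CN\log M}$, and Jensen's inequality concludes the proof.
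\end{proof}

The second lemma plays the role of the large deviation estimates of Jabin and Wang \cite{JW}.

\begin{lemma}\label{lem:modes}
For $k\in2\pi\mathbb Z^3\setminus\{0\}$ and complex numbers $\xi_j,\zeta_j$ of modulus at most one,
\[
\pm\operatorname{Re}\sum_{j\ne l}\xi_j\zeta_l\,e^{-ik\cdot x_{jl}}\preceq CN|k|^{-1/2}(1+\DD).
\]
\end{lemma}

\begin{proof}
For real $g$ on $\T^3$ we have $|\int e^{ik\cdot x}g^2|\le C|k|^{-1/2}\|g\|_{L^2}\|g\|_{\dot H^{1/2}}$, because one of the two frequencies in the convolution has size at least $|k|/2$. Let $\psi$ be real with $\|\psi\|_{L^2}=1$. Put $\epsilon=\langle\psi,\DD\psi\rangle/|k|$ and $S=\sum_j\xi_je^{-ik\cdot x_j}$. For each $l$, apply the preceding bound in the variable $x_l$, on which $S-\xi_le^{-ik\cdot x_l}$ does not depend. The Cauchy--Schwarz inequality gives
\[
\Big|\int\sum_{j\ne l}\xi_j\zeta_le^{-ik\cdot x_{jl}}\,\psi^2\Big|\le C\big(\|S\psi\|_{L^2}+1\big)(N\epsilon)^{1/2}.
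\]
The choice $\zeta=\bar\xi$ yields $\|S\psi\|_{L^2}^2\le CN(1+\epsilon)$. The right side is thus at most $CN(\epsilon^{1/2}+\epsilon)$.
\end{proof}

\section{Proof of the approximate kinetic equation}\label{sec:collision}

This section proves the following statement, under the assumptions of Theorem~\ref{thm:fixed}.

\begin{proposition}\label{prop:kinetic}
For every $\phi\in C_b^\infty(\R^3)$,
\[
\sup_{t\le T/\nu}\Big|\langle\mu^N_t-\mu^N_0,\phi\rangle-\nu\int_0^t\langle Q_\kappa(\mu^N_r),\phi\rangle\ud r\Big|\longrightarrow0\qquad\text{in probability}.
\]
\end{proposition}

We first prove the Kato inequality, then construct the cutoff and bound the energy, and finally introduce the corrector.

\subsection{A many-body Kato inequality}

Define the potential and a majorant of the force by
\[
\Phi(x)=\alpha\sum_j\omega(x-x_j),\qquad A(x)=\alpha\sum_jd(x-x_j)^{-2}.
\]
Let $\Phi_i$ and $A_i$ be the same sums without the term $j=i$. They are evaluated at $x_i$ unless another argument is shown. Note that $\Phi_i\le CA_i$ and $\Phi_i^2\le C\lambda A_i$. We also set
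\[
k_{ii}=\frac{A_i}{\Phi_i},\qquad k_{ij}=\frac{\alpha}{d_{ij}^2\,\Phi_i}\quad(j\ne i).
\]

\begin{lemma}\label{lem:kato}
The following bounds hold uniformly in the configuration.
\begin{enumerate}
\item[(i)] For real $g$ on $\T^3$, $\displaystyle\int\frac{A_i}{\Phi_i}\,g(x_i)^2\ud x_i\le C\big(\|g\|_{L^2}^2+\|g\|_{\dot H^{1/2}}^2\big)$.
\item[(ii)] If $0\le U\le\gamma A_i/\Phi_i$ for a constant $\gamma$, then $U\preceq C\gamma D_i+2\Av_iU$.
\item[(iii)] $\sum_ik_{ij}\le CA_j/\Phi_j$ for every $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the ground state representation, as in \cite{FLS}. For $p,p'>0$ and real $a,a'$ one has $(a-a')^2\ge(p-p')(a^2/p-a'^2/p')$. Integrating against $\mathrm dx\,\lev(\mathrm dy)$ gives
\[
\|g\|_{\dot H^{1/2}}^2\ge\int\frac{D\Phi_i}{\Phi_i}\,g^2 .
\]
By \eqref{eq:omega} and $\omega\ge1$, we have $D\Phi_i\ge cA_i-C\Phi_i$.

(ii) Write $\psi=\Av_i\psi+g$. Then $\psi^2\le2\Av_i(\psi^2)+2g^2$. Apply (i) and the Poincar\'e inequality to $g$, which has mean zero in $x_i$.

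(iii) For $i\ne j$, the triangle inequality gives
\begin{equation}\label{eq:lower}
\Phi_i\ge c\,\alpha\sum_{l\ne j}\frac1{\max(d_{lj},d_{ij})}.
\end{equation}
Here the term $l=i$ is supplied by particle $j$. Let $r$ be a median of the numbers $d_{lj}$, $l\ne j$, for the weights $1/d_{lj}$. The indices with $d_{lj}\le r$ show that $A_j\ge c\Phi_j/r$.

If $d_{ij}\le r$, then \eqref{eq:lower} gives $\Phi_i\ge c\Phi_j$, so these indices $i$ contribute at most $CA_j/\Phi_j$. Suppose $n$ indices satisfy $2^mr<d_{ij}\le2^{m+1}r$. For each of them \eqref{eq:lower} gives $\Phi_i\ge c\alpha n/(2^mr)$, so together they contribute at most $C/(2^mr)$. Summing over $m\ge0$ gives $C/r\le CA_j/\Phi_j$.
\end{proof}

Testing (i) with a bump function shows that $A_i/\Phi_i$ has integral at most $Cr^2$ on any ball of radius $r\le1$. Summing over dyadic shells, we get for all $z$ and $r$
\begin{equation}\label{eq:morrey}
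\int_{\{d(x_i-z)\le r\}}\frac{A_i}{\Phi_i}\,\frac{\mathrm dx_i}{d(x_i-z)}\le Cr .
\end{equation}

\subsection{A logarithmic cutoff for close encounters}

Fix a smooth $\vartheta_0:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For small $\delta>0$ set
\[
\eta=\delta e^{-1/\delta},\qquad \vartheta(z)=\vartheta_0\big(\delta\log(z/\eta)\big),\qquad \theta_i=\vartheta(\Phi_i).
\]
Thus $\theta_i=1$ if $\Phi_i\le\eta$, $\theta_i=0$ if $\Phi_i\ge\delta$, and
\begin{equation}\label{eq:cutoff}
|z\vartheta'(z)|+|z^2\vartheta''(z)|\le C\delta .
\end{equation}
If $\theta_i>0$, no other particle lies within distance $\alpha$ of $x_i$. Hence $\theta_iF_i=-\theta_i\nabla\Phi_i$.

The particles with $\theta_i>0$ generate a small potential at every other particle:
\begin{equation}\label{eq:small-potential}
\alpha\sum_{i\ne j}\frac{\theta_i}{d_{ij}}\le C\min(\Phi_j,\delta).
\end{equation}
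The bound by $\Phi_j$ is clear. For the other, let $i_0\ne j$ be the index with $\theta_{i_0}>0$ closest to $x_j$. Every other such index $i$ has $d_{ii_0}\le2d_{ij}$, and $\alpha/d_{i_0j}\le C\Phi_{i_0}$. So the sum is at most $C\Phi_{i_0}\le C\delta$.

Call $u_i=\alpha\sum_{l\ne i}c_l(x_{il})$ \emph{admissible} if $|c_l|\le C/d$ and $|\nabla c_l|\le C/d^2$. The kernels $c_l$ may depend on the velocities. Then $|u_i|\le C\Phi_i$, and $\Phi_i$ itself is admissible.

\begin{lemma}\label{lem:jumps}
Let $u_i$ be admissible, and let particle $j$ jump by $y$. There is $q=q_{ij}(y)\ge0$ with $\int q^2\,\lev(\mathrm dy)\le Ck_{ij}$ such that
\[
|[\Phi_i]|+|[u_i]|\le C\Phi_i\,q,\qquad |[\theta_i]|\le C\delta q,\qquad |[\theta_iu_i]|\le C\min(\Phi_i,\delta)\,q .
\]
For $j\ne i$ we also have $\Gamma_j(u_i)\le C\alpha^2d_{ij}^{-3}$.
\end{lemma}

\begin{proof}
Put
\[
\sigma(x,y)=\log\Big(1+\frac{|y|}{d(x)}\Big)+\frac{d(x)}{d(x+y)}\one_{\{2|y|\ge d(x)\}} .
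\]
Since $|x|^{-2}$ is locally integrable in dimension three, $\int\sigma(x,y)^2\,\lev(\mathrm dy)\le C/d(x)$. Using the mean value theorem when $2|y|<d(x)$, and the size bounds otherwise, we find
\[
|c_l(x+y)-c_l(x)|\le C\frac{\sigma(x,y)}{d(x)},\qquad \log\frac{\omega(x)}{\omega(x+y)}\le C\sigma(x,y).
\]
This gives the last assertion.

Let $p_l=\alpha\omega(x_{il})/\Phi_i$, so that $\sum_lp_l=1$. Take $q=p_j\sigma(x_{ij},-y)$ if $j\ne i$, and $q=\sum_lp_l\sigma(x_{il},y)$ if $j=i$. The first bound is immediate, and Jensen's inequality gives the bound on $\int q^2\,\lev(\mathrm dy)$. We have $\log(\Phi_i^+/\Phi_i)\le[\Phi_i]/\Phi_i\le Cq$, while $\log(\Phi_i/\Phi_i^+)\le Cq$ by convexity of $-\log$. With \eqref{eq:cutoff}, this bounds $[\theta_i]$.

The map $(z,u)\mapsto\vartheta(z)u$ is $C$-Lipschitz and bounded by $C\delta$ on the cone $|u|\le Cz$. The Lipschitz bound handles $[\theta_iu_i]$ when $\Phi_i\le2\delta$. If $\Phi_i>2\delta$, this jump vanishes unless $\Phi_i^+<\delta$, and then $q\ge c$.
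\end{proof}

The averages arising from Lemma~\ref{lem:kato}(ii) will be bounded by three quantities:
\[
\mathcal U_i=\|\Phi_i(\cdot)\|_{\dot H^{1/2}}^2,\qquad
\mathcal N=\#\{i:\Phi_i\ge\eta/2\},\qquad
\mathcal Z=\int_{\{\Phi\ge\eta\}}(1+\Phi)A\ud x .
\]

\begin{lemma}\label{lem:encounters}
We have $N\mathcal U_i\preceq C\HH$ and $N\mathcal Z+\lambda\mathcal N\preceq o(1)\HH$.
\end{lemma}

\begin{proof}
Let $\mathcal O=\|\Phi-\int\Phi\|_{L^2}^2$. Expand $\mathcal U_i$ and $\mathcal O$ in Fourier series, and apply Lemma~\ref{lem:modes} to the off-diagonal terms. Since $\sum_k|k|^{-3}\hat\varrho(\alpha k)^2\le C\Lambda$ and $\sum_k|k|^{-7/2}<\infty$,
\[
\mathcal U_i\preceq CN\alpha^2(\Lambda+\DD),\qquad \mathcal O\preceq CN\alpha^2(1+\DD).
\]
This proves the first claim, and $N\mathcal O\preceq o(1)\HH$ by \eqref{eq:negligible}. As $\int\Phi\le C\lambda\le\eta/4$, we also have
\begin{equation}\label{eq:cheb}
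\int_{\{\Phi\ge\eta/2\}}(1+\Phi)\ud x\le C_\delta\mathcal O .
\end{equation}
Since $1\le CA_i/\Phi_i$, Lemma~\ref{lem:kato}(ii) and \eqref{eq:cheb} give $\mathcal N\preceq C\DD+C_\delta N\mathcal O\preceq C\HH$.

For $\mathcal Z$, write $\Phi(x)=\Phi_l(x)+\alpha\omega(x-x_l)$, where the last term is bounded. If $\Phi(x)\ge\eta$, then $\Phi_l(x)\ge\eta/2$ or $d(x-x_l)\le C\alpha/\eta$. Hence
\[
\mathcal Z\le C_\delta N\alpha^2+C\alpha\sum_lY_l,\qquad
Y_l:=\int_{\{\Phi_l(x)\ge\eta/2\}}\frac{1+\Phi_l(x)}{d(x-x_l)^2}\ud x .
\]
From $\int d(x-x_j)^{-1}d(x-x_l)^{-2}\ud x\le C/d_{jl}$ we get $Y_l\le C_\delta\Phi_l\le C_\delta\lambda A_l/\Phi_l$. By \eqref{eq:cheb}, $\Av_lY_l\le C_\delta\mathcal O$. Lemma~\ref{lem:kato}(ii) now gives
\[
N\mathcal Z\preceq C_\delta\big(N^2\alpha^2+\lambda^2\DD+\lambda N\mathcal O\big)\preceq o(1)\HH. \qedhere
\]
\end{proof}

The next lemma replaces a force term by its average over one particle.

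\begin{lemma}\label{lem:replace}
Let $G$ be $D\Phi_i$ or a component of $\nabla\Phi_i$. Let $(m,m_0)$ be either $(\theta_i,1)$ or $(\theta_iu_i,\delta)$ with $u_i$ admissible. Then
\[
\pm\big(mG-\Av_i(mG)\big)\preceq Cm_0\,(D_i+\mathcal U_i).
\]
\end{lemma}

\begin{proof}
Fix the other positions and write $\psi=\bar\psi+g$ with $\bar\psi=\Av_i\psi$. Then
\[
\int\big(mG-\Av_i(mG)\big)\psi^2\ud x_i=2\bar\psi\int mGg+\int mGg^2-\|g\|_{L^2}^2\int mG .
\]
We have $|mG|\le Cm_0A_i/\Phi_i$, so Lemma~\ref{lem:kato}(i) bounds the last two terms by $Cm_0\|g\|_{\dot H^{1/2}}^2$.

By Lemma~\ref{lem:jumps}, $|m|\le Cm_0$ and $\Gamma_i(m)\le Cm_0^2A_i/\Phi_i$. Writing $[mg]=m^+[g]+g[m]$ and using Lemma~\ref{lem:kato}(i) again, we obtain $\|mg\|_{\dot H^{1/2}}\le Cm_0\|g\|_{\dot H^{1/2}}$. Since $G$ has mean zero and $\|G\|_{\dot H^{-1/2}}^2\le\mathcal U_i$, the first term is at most $Cm_0(\bar\psi^2\,\mathcal U_i+\|g\|_{\dot H^{1/2}}^2)$. Integrate over the other positions.
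\end{proof}

\subsection{Energy and impulse bounds}

The noise lowers the potential energy of close pairs. This controls the total energy, and also the exact, unsoftened force during close encounters. Let $A_i^0=\alpha\sum_{j\ne i}|x_{ij}|^{-2}$, so that $|F_i|+A_i\le CA_i^0$.

\begin{proposition}\label{prop:energy}
With constants independent of $\delta$,
\[
\Prob(t_M<T/\nu)\le\frac{C\log M}{\sqrt M},\qquad
\E\int_0^{t_M}\sum_is_i(1-\theta_i)A_i^0\ud t\le C_MN .
\]
\end{proposition}

\begin{proof}
Where $\theta_i<1$ we have $A_i^0\ge c\eta$, which is large compared with $\lambda$. Hence $\alpha\sum_jDW(x_{ij})\ge cA_i^0$ there. By \eqref{eq:energy} and the last bound in \eqref{eq:omega},
\[
\mathcal L\mathcal E\le-c\sum_is_i(1-\theta_i)A_i^0+\kappa b,\qquad
b:=\sum_is_i\theta_i\Big(-D\Phi_i+C\alpha^3\sum_{j\ne i}d_{ij}^{-4}\Big).
\]
Since $D\Phi_i$ has mean zero in $x_i$, we have $|\Av_i(\theta_iD\Phi_i)|\le C\mathcal Z$. Lemma~\ref{lem:replace} then gives
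$-\theta_iD\Phi_i\preceq C(D_i+\mathcal U_i+\mathcal Z)$.
The function $\theta_i\alpha^3\sum_jd_{ij}^{-4}$ is at most $A_i/\Phi_i$, and its average in $x_i$ is at most $CN\alpha^2$. Lemmas~\ref{lem:kato}(ii) and~\ref{lem:encounters} therefore give $b\preceq C\sqrt M\,\HH$.

As $\E\mathcal E_0\le CN$, Dynkin's formula and Lemma~\ref{lem:FK} yield
\[
\E\mathcal E_{t_M}+c\,\E\int_0^{t_M}\sum_is_i(1-\theta_i)A_i^0\ud t\le CN\sqrt M\log M .
\]
Finally, $\mathcal E\ge0$, and $\mathcal E_{t_M}\ge MN$ if $t_M<T/\nu$.
\end{proof}

\subsection{The corrector and the collision operator}

Fix $\phi\in C_b^\infty(\R^3)$ and let $K=-\nabla\omega$. With $z=v-v_*$ and $\beta=\kappa(\langle v\rangle+\langle v_*\rangle)$, define a function $\chi(x,v,v_*)$ of mean zero in $x$ by
\[
\hat\chi(k,v,v_*)=\frac{\hat K(k)\cdot\nabla\phi(v)}{\beta|k|-ik\cdot z},\qquad
\hat K(k)=-\frac{4\pi ik}{|k|^2}\,\hat\varrho(\alpha k).
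\]
It solves
\begin{equation}\label{eq:cell}
(z\cdot\nabla_x-\beta D)\chi=-K\cdot\nabla\phi(v).
\end{equation}
The symbol is $\hat\varrho(\alpha k)$ times a function of $k$ that is homogeneous of degree $-2$. Because $|z|\le\beta/\kappa$ and $\beta\ge2\kappa$, this function and its first derivatives in $(v,v_*)$ are smooth on the unit sphere, uniformly in $(v,v_*)$. A dyadic decomposition shows that $\chi$, $\nabla_v\chi$ and $\nabla_{v_*}\chi$ are bounded by $C/d$, and that their $x$-gradients are bounded by $C/d^2$.

Write $\chi_{ij}=\chi(x_{ij},v_i,v_j)$ and set
\[
u_i=\alpha\sum_{j\ne i}\chi_{ij},\qquad
a_i=\alpha\sum_{j\ne i}\nabla_{v_i}(\chi_{ij}+\chi_{ji}),\qquad
h_i=\phi(v_i)+u_i,\qquad
\Psi=\sum_i\theta_ih_i .
\]
Both $u_i$ and $a_i$ are admissible. By \eqref{eq:cell} and $\theta_iF_i=-\theta_i\nabla\Phi_i$, the term $F_i\cdot\nabla\phi(v_i)$ cancels:
\[
\theta_i\mathcal Lh_i=\theta_i\,\alpha\sum_{j\ne i}\big(F_i\cdot\nabla_{v_i}\chi_{ij}+F_j\cdot\nabla_{v_j}\chi_{ij}\big).
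\]
It follows that $\mathcal L\Psi=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\sum_i\theta_i\,a_i\cdot F_i,&
I_2&=-\alpha\sum_{i\ne j}\theta_j(1-\theta_i)\,F_j\cdot\nabla_{v_j}\chi_{ij},\\
I_3&=\alpha\sum_{i\ne j}(1-\theta_j)\theta_i\,F_j\cdot\nabla_{v_j}\chi_{ij},&
I_4&=\sum_i\big(\mathcal L(\theta_ih_i)-\theta_i\mathcal Lh_i\big).
\end{align*}
The first term contains the collision operator. Let $\mu=\frac1N\sum_i\delta_{v_i}$.

\begin{lemma}\label{lem:I1}
We have $\pm\big(I_1-N\nu\langle Q_\kappa(\mu),\phi\rangle\big)\preceq C\delta\,\HH$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:replace} and~\ref{lem:encounters}, we may replace $I_1$ by $-\sum_i\Av_i(\theta_ia_i\cdot\nabla\Phi_i)$ with an error bounded by $C\delta\HH$. Removing $\theta_i$ costs at most $CN\mathcal Z$. By Parseval's identity,
\[
-\Av_i(a_i\cdot\nabla\Phi_i)=\alpha^2\sum_{k\ne0}\frac{\hat\varrho(\alpha k)^2}{|k|^3}\sum_{j,l\ne i}H_{ij}\Big(\frac k{|k|}\Big)e^{-ik\cdot x_{jl}},
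\]
where
\[
H_{ij}(e)=16\pi^2\,\nabla_v\cdot\bigg(\frac{(e\otimes e)\big(\nabla\phi(v)-\nabla\phi(v_*)\big)}{\beta-ie\cdot z}\bigg)\bigg|_{(v,v_*)=(v_i,v_j)} .
\]
The functions $H_{ij}$ are uniformly smooth on $S^2$. By Lemma~\ref{lem:modes}, the terms with $j\ne l$, summed over $i$, are bounded as forms by $CN^2\alpha^2(1+\DD)\preceq o(1)\HH$.

For $j=l$, comparison of the lattice sum with an integral gives
\begin{align*}
\sum_{k\ne0}\frac{\hat\varrho(\alpha k)^2}{|k|^3}H_{ij}\Big(\frac k{|k|}\Big)
&=\frac{\Lambda}{(2\pi)^3}\int_{S^2}H_{ij}(e)\ud e+O(1)\\
&=2\pi\Lambda\,\nabla_v\cdot\Big(\mathfrak a_\kappa\big(\nabla\phi(v)-\nabla\phi(v_*)\big)\Big)(v_i,v_j)+O(1).
\end{align*}
In the second line we used \eqref{eq:akappa} and the fact that the imaginary part is odd in $e$. Multiplying by $\alpha^2$ and summing over $i\ne j$ gives $N\nu\langle Q_\kappa(\mu),\phi\rangle+O(N^2\alpha^2+\nu)$. The last error is $o(N\nu)$.
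\end{proof}

We next bound the terms created by the cutoff.

\begin{lemma}\label{lem:cutoff-errors}
We have
\[
|I_2|+|I_4|+\sum_{i,j}s_j\Gamma_j(\theta_i)\preceq C\delta\,\HH,\qquad |I_3|\le C\delta\sum_j(1-\theta_j)A_j^0 .
\]
\end{lemma}

\begin{proof}
The bound on $I_3$ follows from \eqref{eq:small-potential}. For the other terms we use that, for $i\ne j$,
\begin{equation}\label{eq:dichotomy}
\one_{\{\Phi_i\ge\eta\}}\le\one_{\{\Phi_i-\alpha\omega(x_{ij})\ge\eta/2\}}+\one_{\{d_{ij}\le C\alpha/\eta\}}.
\end{equation}
The first indicator on the right does not depend on $x_j$, and its sum over $i$ is at most $\mathcal N$.

\smallskip
\emph{The term $I_2$.} We have $|I_2|\le C\sum_jU_j$, where
\[
U_j:=\theta_jA_j\,\alpha\sum_{i\ne j}\frac{\one_{\{\Phi_i\ge\eta\}}}{d_{ij}}\le C\delta^2\frac{A_j}{\Phi_j}.
\]
Since $\theta_jA_j\le A_j/\Phi_j$, the bounds \eqref{eq:morrey} and \eqref{eq:dichotomy} give $\Av_jU_j\le C_\delta(\alpha\mathcal N+N\alpha^2)$. Lemmas~\ref{lem:kato}(ii) and~\ref{lem:encounters} yield $|I_2|\preceq C\delta\HH$.

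\smallskip
\emph{A pointwise bound for $I_4$.} The product rule reads
\[
\mathcal L(\theta_ih_i)-\theta_i\mathcal Lh_i=h_i\vartheta'(\Phi_i)\,\mathcal L\Phi_i+\kappa\sum_js_j\int R_{ij}\,\lev(\mathrm dy),
\qquad
R_{ij}:=[\theta_i]\,h_i^+-\vartheta'(\Phi_i)[\Phi_i]\,h_i,
\]
where the jumps in $R_{ij}$ are those of particle $j$. By \eqref{eq:omega}, $|\mathcal L\Phi_i|\le C\Phi_i\sum_js_jk_{ij}$.

We claim that $|R_{ij}|\le C\delta q^2$, with $q$ from Lemma~\ref{lem:jumps}. Suppose first that $q\le c$, with $c$ small. Then $R_{ij}$ vanishes unless $\Phi_i\le2\delta$. In that case $h_i$ is bounded, and Taylor's formula with \eqref{eq:cutoff} applies to
\[
R_{ij}=\big([\theta_i]-\vartheta'(\Phi_i)[\Phi_i]\big)h_i+[\theta_i][u_i].
\]
Suppose now that $q>c$. If $[\theta_i]\ne0$, then $\min(\Phi_i,\Phi_i^+)\le\delta$, so $|h_i^+|\le C(1+q)$. Both terms in the definition of $R_{ij}$ are then at most $C\delta q(1+q)\le C\delta q^2$. This proves the claim.

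Consequently $|I_4|+\sum_{i,j}s_j\Gamma_j(\theta_i)\le C\sum_{i,j}s_jr_{ij}$, where
\[
r_{ij}:=\delta k_{ij}\one_{\{\Phi_i\ge\eta\}}+\int\big(|R_{ij}|+[\theta_i]^2\big)\,\lev(\mathrm dy)\le C\delta k_{ij}.
\]
By Lemma~\ref{lem:kato}(iii), $\sum_ir_{ij}\le C\delta A_j/\Phi_j$.

\smallskip
\emph{The average of $r_{ij}$.} The integrand in $r_{ij}$ is at most $Cq^2$, and it vanishes if both $\Phi_i$ and $\Phi_i^+$ are below $\eta$. If $\Phi_i<\eta\le\Phi_i^+$, then $R_{ij}=(\vartheta(\Phi_i^+)-1)h_i^+$. Moreover $1-\vartheta(\Phi_i^+)\le C([\Phi_i]/\Phi_i^+)^2$, by Taylor's formula at $\eta$ if $\Phi_i^+\le2\eta$, and trivially otherwise. For such jumps the integrand is thus at most
\[
C(1+\Phi_i^+)\big([\Phi_i]/\Phi_i^+\big)^2 .
\]
The measure $\mathrm dx_j\,\lev(\mathrm dy)$ is invariant under reversal of the jump. Reversal turns this bound into one that is at most $C(1+\Phi_i)q^2\one_{\{\Phi_i\ge\eta\}}$. Altogether,
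\[
\Av_jr_{ij}\le C_\delta\,\Av_j\big(\Phi_ik_{ij}\one_{\{\Phi_i\ge\eta\}}\big).
\]
For $i=j$ the right side is at most $C_\delta\mathcal Z$. For $i\ne j$ we have $\Phi_ik_{ij}=\alpha d_{ij}^{-2}$, and we use \eqref{eq:dichotomy}. This gives $\sum_i\Av_jr_{ij}\le C_\delta(\mathcal Z+\alpha\mathcal N+N\alpha^2)$. By Lemmas~\ref{lem:kato}(ii) and~\ref{lem:encounters},
\[
\sum_{i,j}s_jr_{ij}\preceq C\delta\,\DD+C_\delta\sqrt M\,\big(N\mathcal Z+\lambda\mathcal N+N^2\alpha^2\big)\preceq C\delta\,\HH. \qedhere
\]
\end{proof}

It remains to bound the martingale $\mathfrak M_t=\Psi_t-\Psi_0-\int_0^t\mathcal L\Psi\ud r$.

\begin{lemma}\label{lem:martingale}
We have $\E\sup_{t\le t_M}\mathfrak M_t^2\le C_M\delta N^2$.
\end{lemma}

\begin{proof}
The predictable quadratic variation has density $\kappa\sum_js_j\Gamma_j(\Psi)$. When particle $j$ jumps,
\[
[\Psi]=\phi(v_j)[\theta_j]+\sum_{i\ne j}h_i^+[\theta_i]+[\theta_ju_j]+\sum_{i\ne j}\theta_i[u_i].
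\]
For $i\ne j$ we have $|[\Phi_i]|\le C$, so $h_i^+$ is bounded whenever $[\theta_i]\ne0$. The first two terms therefore contribute at most $CN\sum_i\Gamma_j(\theta_i)$ to $\Gamma_j(\Psi)$. By Lemma~\ref{lem:jumps}, Minkowski's inequality and \eqref{eq:small-potential}, the last two contribute at most
\[
C\min(\Phi_j,\delta)A_j+C\Big(\alpha\sum_{i\ne j}\theta_id_{ij}^{-3/2}\Big)^2
\le C\min(\Phi_j,\delta)A_j\le C(1-\theta_j)A_j^0+C\theta_j\Phi_jA_j .
\]
Since $A_j\le C(D\Phi_j+\lambda)$, we have $\Av_j(\Phi_jA_j)\le C(\mathcal U_j+\lambda^2)$. Lemmas~\ref{lem:kato}(ii) and~\ref{lem:encounters} give
\[
\sum_js_j\theta_j\Phi_jA_j-C_MN\lambda^2\preceq C_M\HH .
\]
Now apply Doob's inequality, Lemmas~\ref{lem:FK} and~\ref{lem:cutoff-errors}, and Proposition~\ref{prop:energy}:
\[
\E\sup_{t\le t_M}\mathfrak M_t^2\le C_M\big(\delta N^2+N+N\lambda^2/\nu\big).
\]
Finally, $N\lambda^2/\nu=N^2/(2\pi\Lambda)=o(N^2)$.
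\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kinetic}]
Apply Lemma~\ref{lem:FK} to the form bounds of Lemmas~\ref{lem:I1} and~\ref{lem:cutoff-errors}. Use Proposition~\ref{prop:energy} for $I_3$, and Lemma~\ref{lem:martingale} for the martingale. We obtain
\begin{equation}\label{eq:almost}
\E\sup_{t\le t_M}\Big|\frac{\Psi_t-\Psi_0}N-\nu\int_0^t\langle Q_\kappa(\mu^N_r),\phi\rangle\ud r\Big|\le C_M\delta^{1/2}.
\end{equation}
For $\phi=1$ we have $\Psi=\sum_i\theta_i$, and the integral vanishes. At time zero, $\E(1-\theta_i)\le\E\Phi_i/\eta\le C\lambda/\eta\to0$. Hence
\[
\E\sup_{t\le t_M}\frac1N\sum_i(1-\theta_i)\le C_M\delta^{1/2}.
\]
For general $\phi$ we have $|\Psi/N-\langle\mu^N,\phi\rangle|\le C\delta+\frac CN\sum_i(1-\theta_i)$. So \eqref{eq:almost} also holds with $\langle\mu^N,\phi\rangle$ in place of $\Psi/N$. Let $N\to\infty$, then $\delta\to0$, and then $M\to\infty$, using Proposition~\ref{prop:energy}.
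\end{proof}

\subsection{Discussion: the role of the assumptions}

The condition $\lambda\to0$ enters through \eqref{eq:negligible}, and it keeps the background potential below the level $\eta$. For $\lambda$ of order one the lowest Fourier modes have collective dynamics, and one expects to need a Penrose stability condition. Repulsion is used in Proposition~\ref{prop:energy} and in the construction of the process. The factor $\langle v\rangle$ in the noise makes the corrector uniform in the velocities, and lets $\DD$ absorb the transport of the cutoff by fast particles. We do not treat fixed $\lambda$, attractive forces, or the sequential analogue of \eqref{eq:system}.

\section{Convergence of empirical measures}\label{sec:convergence}

\subsection{Proof of Theorem~\ref{thm:fixed}}

By the symmetry of $\mathfrak a_\kappa$, we can write $\langle Q_\kappa(\mu),\phi\rangle=\langle\mu,L_\mu\phi\rangle$, where
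\[
L_\mu\phi=\Big(\int\mathfrak a_\kappa\,\mu(\mathrm dv_*)\Big):\nabla^2\phi+\Big(\int(\nabla_v-\nabla_{v_*})\cdot\mathfrak a_\kappa\,\mu(\mathrm dv_*)\Big)\cdot\nabla\phi .
\]
The diffusion matrix is nonnegative, and the coefficients are bounded in $C_b^\infty$ uniformly in $\mu$. In the supremum norm they are Lipschitz in $\mu$ for the dual norm $\|\cdot\|_*$ of $C_b^2$.

Let $\mu$ and $\mu'$ be two weak solutions with the same initial datum. Given $\phi\in C_b^\infty$, solve $\partial_r\phi_r+L_{\mu_r}\phi_r=0$ backwards from $\phi_\tau=\phi$. Oleinik's estimate for degenerate parabolic equations \cite[Section~3.2]{SV} gives $\|\phi_r\|_{C_b^2}\le C\|\phi\|_{C_b^2}$. Therefore
\[
\langle\mu_\tau-\mu'_\tau,\phi\rangle=\int_0^\tau\langle\mu'_r,(L_{\mu_r}-L_{\mu'_r})\phi_r\rangle\ud r
\le C\|\phi\|_{C_b^2}\int_0^\tau\|\mu_r-\mu_r'\|_*\ud r .
\]
Gronwall's inequality gives uniqueness.

The paths $\tau\mapsto\mu^N_{\tau/\nu}$ are continuous. By Proposition~\ref{prop:energy}, their second moments are bounded in probability, uniformly on $[0,T]$. By Proposition~\ref{prop:kinetic}, each $\langle\mu^N_{\tau/\nu},\phi\rangle$ is uniformly close in probability to a Lipschitz function with a fixed constant. Their laws are thus tight in $C([0,T];\mathcal P(\R^3))$.

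The map $\mu\mapsto\langle Q_\kappa(\mu),\phi\rangle$ is bounded and weakly continuous, and $\mu^N_0\to f_0$. Every limit point is therefore concentrated on weak solutions starting from $f_0$. This proves existence, and uniqueness gives convergence in probability. The second moment bound upgrades weak convergence to convergence in $\mathcal W_1$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:kappa}

From now on, constants are independent of $\kappa$. Write $w=\langle v\rangle$. Theorem~\ref{thm:main} follows from Theorem~\ref{thm:fixed} and the next lemma, because $\mathcal W_1(f^\kappa,f)\le C\|w^4(f^\kappa-f)\|_{L^2}$.

\begin{lemma}
Under the assumptions of Theorem~\ref{thm:main}, $\sup_{\tau\le T}\|w^4(f^\kappa_\tau-f_\tau)\|_{L^2}\le C\kappa$ for small $\kappa$.
\end{lemma}

\begin{proof}
For fixed $\kappa$, $f^\kappa$ solves a linear Fokker--Planck equation with $C_b^\infty$ coefficients and Schwartz initial datum. Hence $f^\kappa\in C([0,T];\mathcal S)$, which justifies the computations below.

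\smallskip
\emph{The kernel.} Put $\rho=\beta/|z|$ and
\[
J_0=\frac2\pi\arctan\frac1\rho,\qquad J_2=\frac{2\rho}\pi\Big(1-\rho\arctan\frac1\rho\Big).
\]
Polar coordinates in \eqref{eq:akappa} give
\[
\mathfrak a(z,\beta)=(J_0-J_2)\,\mathfrak a_0(z)+2J_2\,\frac{z\otimes z}{|z|^3}.
\]
Thus $\mathfrak a$ extends smoothly to $(\R^3\times[0,\infty))\setminus\{0\}$, with $\mathfrak a(z,0)=\mathfrak a_0(z)$. It is homogeneous of degree $-1$, and positive definite for $\beta>0$. It follows that
\begin{equation}\label{eq:kernel}
|\mathfrak a_\kappa|\le\frac C{|z|},\qquad
|\nabla_{v_*}\mathfrak a_\kappa|\le\frac C{|z|^2},\qquad
|\mathfrak a_\kappa-\mathfrak a_0|\le\frac{C\beta}{|z|^2},\qquad
\mathfrak a_\kappa\ge\frac{c\,|z|\,\mathfrak a_0(z)}{|z|+\beta}.
\end{equation}

\smallskip
\emph{The coefficients.} Set
\[
\mathsf A_g=\int\mathfrak a_\kappa g_*\ud v_*,\qquad \mathsf B_g=\int\mathfrak a_\kappa\nabla g_*\ud v_* .
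\]
By \eqref{eq:kernel}, $\|\mathsf A_g\|_{L^\infty}\le C\|w^4g\|_{L^2}$ and $|\mathsf B_g|\le C|\cdot|^{-2}*|g|$. Split this convolution at $|v-v_*|=w/4$, and use the Hardy--Littlewood--Sobolev inequality on the near part. This gives $|\mathsf B_g|\le B_1+B_2$ with
\begin{equation}\label{eq:B}
\|w^2B_1\|_{L^\infty}+\|w^4B_2\|_{L^6}\le C\|w^4g\|_{L^2}.
\end{equation}

Let $u=f^\kappa-f$, $Y=\|w^4u\|_{L^2}$ and $Z=\|w^{5/2}\nabla u\|_{L^2}$. We work on the maximal interval where $Y\le1$. There the classical lower bound $\mathsf A_{f^\kappa}\ge cw^{-3}I$ holds. Indeed, half of the mass of $f^\kappa$ lies in a fixed ball. Let $\xi$ be a unit vector. The points $v_*$ of this ball for which $v-v_*$ makes an angle at most $\epsilon/w$ with $\pm\xi$ form a set of volume at most $C\epsilon^2$. By the $L^2$ bound, this set has mass at most $1/4$ for a small fixed $\epsilon$. On the rest of the ball, \eqref{eq:kernel} gives $\xi\cdot\mathfrak a_\kappa\xi\ge cw^{-3}$.

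\smallskip
\emph{The energy estimate.} The difference solves $\partial_\tau u=\nabla\cdot(\mathsf A_{f^\kappa}\nabla u+\mathsf J)$, where
\[
\mathsf J=-\mathsf B_{f^\kappa}u+\mathsf A_u\nabla f-\mathsf B_uf+\int(\mathfrak a_\kappa-\mathfrak a_0)\big(f_*\nabla f-f\nabla f_*\big)\ud v_* .
\]
By \eqref{eq:kernel}, the last integral is bounded by $C\kappa w(f+|\nabla f|)$. By \eqref{eq:B} and the Gagliardo--Nirenberg inequality,
\[
\|w^{11/2}\mathsf J\|_{L^2}\le C\big(Y+\|w^{3/2}u\|_{L^3}+\kappa\big)\le C\big(Y+Y^{1/2}Z^{1/2}+\kappa\big).
\]
Testing the equation with $w^8u$ and using Young's inequality, we get
\[
\frac{\mathrm d}{\mathrm d\tau}Y^2\le-cZ^2+CY^2+C\|w^{11/2}\mathsf J\|_{L^2}(Y+Z)\le C(Y^2+\kappa^2).
\]
Since $Y(0)=0$, Gronwall's inequality gives $Y\le C\kappa$. For small $\kappa$ the interval where $Y\le1$ is therefore all of $[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chaos}]
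For large $n$, choose an increasing sequence $N_n$ such that the probability in Theorem~\ref{thm:main} with $\kappa=1/n$ is at most $1/n$ for all $N\ge N_n$. Set $\kappa_N=1/n$ for $N_n\le N<N_{n+1}$. This gives the first claim. The particles are exchangeable, so convergence of the empirical measure to a deterministic limit implies the second \cite[Proposition~2.2]{Sznitman}.
\end{proof}

\end{document}
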